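\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Badly approximable points on curves and Cantor sets]{The exact dimension of badly approximable points on curves and Cantor sets}
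\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the set $\Bad(\eps)\subset\R^d$ of vectors with approximation constant at least $\eps$. We prove that it meets every planar arc of nonvanishing curvature in Hausdorff dimension exactly $\dim_H\Bad(\eps)-1$, for all small $\eps$ outside a countable set. Codimensions also add when $\Bad(\eps)$ meets a missing-digit set, in any dimension. As an application, for all large $N$ we determine the dimension of the set of points in the middle-third Cantor set whose partial quotients are eventually at most $N$.

The proof rests on a smoothing inequality. When we count orbits that remain in a compact set of lattices, the measure on the curve or Cantor set may be thickened at an exponentially small cost, whose exponent does not depend on the compact set. This turns equidistribution with a rate into an exact dimension formula.
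\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $d\geq1$ and a norm on $\R^d$. For $\eps>0$, let
\[
\Bad(\eps)=\Big\{z\in\R^d:\ \liminf_{q\to\infty}\,q\cdot\dist(qz,\Z^d)^d\geq\eps\Big\},
\qquad D(\eps)=\dim_H\Bad(\eps).
\]
The union of these sets is the set of \emph{badly approximable} vectors. Given a curve or a fractal $\Sigma\subset\R^d$, we ask for the dimension of $\Sigma\cap\Bad(\eps)$. If the two sets behaved as though they were in general position, the answer would be
\begin{equation}\label{eq:main}
\dim_H\big(\Sigma\cap\Bad(\eps)\big)=\dim_H\Sigma+D(\eps)-d.
\end{equation}
We prove this identity for planar curves and missing-digit sets when $\eps$ is small, apart from countably many values of $\eps$ if $d\geq 2$. The set $\Sigma$ is fixed; no random translation or rotation is applied to it.

As an application, let $\mathcal C$ be the middle-third Cantor set, and let $\cA_N$ be the set of irrationals with only finitely many partial quotients larger than $N$. For every sufficiently large $N$,
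\[
\dim_H(\mathcal C\cap\cA_N)=\frac{\log2}{\log3}+\dim_H\cA_N-1 .
\]

\subsection{Preliminaries}

Jarn\'ik \cite{Ja} for $d=1$ and Schmidt \cite{Sc} in general proved that $D(\eps)\to d$ as $\eps\to0$. The first-order term of $d-D(\eps)$ is due to Hensley \cite{He} when $d=1$. In higher dimensions it was found by Simmons \cite{Si}, after bounds by Broderick--Kleinbock \cite{BK}.

Less is known on subsets. Davenport asked whether the parabola contains badly approximable points. Badziahin--Velani \cite{BV} and Beresnevich \cite{Be} proved that such points have full dimension on nondegenerate planar curves and on analytic nondegenerate manifolds, respectively. An--Beresnevich--Velani \cite{ABV} proved the winning property on planar curves. Full dimension on fractals such as $\mathcal C$ is due to Kleinbock--Weiss \cite{KW} and Kristensen--Thorn--Velani \cite{KTV}, and Broderick--Fishman--Simmons \cite{BFS} bounded the dimension deficit on $\mathcal C$ by a power of $\eps$. These theorems describe the limit $\eps\to0$. We know of no earlier exact formula at a fixed $\eps$.

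Equation \eqref{eq:main} is also an instance of Furstenberg's principle that arithmetically unrelated sets should be transverse. For sets invariant under two multiplicatively independent integer bases, Shmerkin \cite{Sh} and Wu \cite{Wu} proved the upper bound predicted by this principle. Wu points to intersections of linear with nonlinear Cantor sets as a natural further problem. Our result for $\mathcal C\cap\cA_N$ gives the upper bound for such a pair, together with the matching lower bound.

\subsection{Bounded orbits}

Let $X=\mathrm{SL}_{d+1}(\R)/\mathrm{SL}_{d+1}(\Z)$ be the space of unimodular lattices, with Haar probability measure $m$. Put
\[
u(z)=\begin{pmatrix}I_d&z\\0&1\end{pmatrix},\qquad
a_t=\begin{pmatrix}e^{t/(d+1)}I_d&0\\0&e^{-dt/(d+1)}\end{pmatrix},\qquad
y_t(z)=a_tu(z)\Z^{d+1}.
\]
Then $a_tu(z)a_{-t}=u(e^tz)$. We give $X$ the distance induced by the right-invariant Riemannian metric that equals the Frobenius inner product at the identity. For $f:X\to\R$, write $\|f\|=\sup|f|+\Lip(f)$.

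For a compact set $K\subset X$, let $K^r$ be its closed $r$-neighborhood, and define
\[
S_n(K)=\{y\in X: a_ty\in K\text{ for }0\leq t\leq n\},\qquad S_\infty(K)=\bigcap_n S_n(K),
\]
\[
E(K)=\{z\in\R^d:\dist(y_t(z),K)\to0\text{ as }t\to\infty\}.
\]

\begin{definition}
The \emph{deficit} of $K$ is
\[
\rho(K)=d-\sup_{y\in X}\dim_H\{v\in\R^d:u(v)y\in S_\infty(K)\}.
\]
\end{definition}

Give $\R^d\times\R$ the maximum of the fixed norm and the absolute value. Let $K_\eps$ be the compact set of lattices with no nonzero vector shorter than $\eps^{1/(d+1)}$. Dani's correspondence \cite{Da} states that $\Bad(\eps)=E(K_\eps)$.

\subsection{Main results I}

\begin{theorem}\label{thm:curves}
Let $\Sigma\subset\R^2$ be a compact embedded $C^\infty$ arc with nowhere vanishing curvature. There is $\eps_0>0$ such that
\[
\dim_H\big(\Sigma\cap\Bad(\eps)\big)=D(\eps)-1
\]
for every $\eps<\eps_0$ at which $D$ is continuous.
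\end{theorem}

Since $D$ is monotone, this excludes at most countably many values of $\eps<\eps_0$.

\begin{definition}
Let $b\geq2$ be an integer, and let $\cD\subset\{0,\ldots,b-1\}^d$ not be contained in an affine hyperplane. We call $\Sigma=\{\sum_{i\geq1}b^{-i}e_i:e_i\in\cD\}$ a \emph{digit set}.
\end{definition}

\begin{theorem}\label{thm:digits}
For every digit set $\Sigma\subset\R^d$, there is $\eps_0>0$ such that \eqref{eq:main} holds for every $\eps<\eps_0$ at which $D$ is continuous. If $d=1$, it holds for every $\eps<\eps_0$.
\end{theorem}

\begin{theorem}\label{thm:cf}
For every digit set $\Sigma\subset\R$ and all sufficiently large $N$,
\[
\dim_H(\Sigma\cap\cA_N)=\dim_H\Sigma+\dim_H\cA_N-1.
\]
\end{theorem}

\subsection{Main results II}

All three theorems follow from one statement about compact subsets of $X$.

\begin{definition}
A \emph{patch} is the image $\Sigma$ of a smooth embedding $\varphi:[0,1]^\alpha\to\R^d$. It is \emph{equidistributing} if, for every smooth $w:[0,1]^\alpha\to\R$, there are $C,\kappa>0$ such that
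\begin{equation}\label{eq:patch}
\Big|\int w(s)\Big(f\big(y_t(\varphi(s))\big)-\int f\,dm\Big)ds\Big|\leq Ce^{-\kappa t}\|f\|
\end{equation}
for all $t\geq0$ and all bounded Lipschitz $f$.
\end{definition}

\begin{theorem}\label{thm:transfer}
Let $\Sigma\subset\R^d$ be a digit set or an equidistributing patch, and let $\alpha=\dim_H\Sigma$. There is $\rho_0>0$ such that every compact $K\subset X$ with $\rho(K)\leq\rho_0$ satisfies
\[
\dim_H\big(\Sigma\cap E(K)\big)\;\leq\;\alpha-\rho(K)\;\leq\;\dim_H\big(\Sigma\cap E(K^{r})\big)\qquad(r>0).
\]
\end{theorem}

\begin{remark}
We do not compute $\eps_0$, and we make no claim for larger $\eps$. For manifolds in $\R^d$ with $d\geq3$, Theorem~\ref{thm:transfer} takes \eqref{eq:patch} as a hypothesis. For planar curves and digit sets, the required equidistribution is supplied by theorems of Yang \cite{Ya} and B\'enard--He--Zhang \cite{BHZ1,BHZ2}.
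\end{remark}

\subsection{Roadmap}

Section~\ref{sec:examples} gives examples. Section~\ref{sec:smoothing} proves the smoothing inequality, and Section~\ref{sec:upper} iterates it to obtain the upper bound in Theorem~\ref{thm:transfer}. Section~\ref{sec:thin} shows that a small family of balls contains a small share of the surviving orbits. Section~\ref{sec:lower} uses this to prove the lower bound and deduces Theorems~\ref{thm:curves} and~\ref{thm:digits}. Appendix~\ref{app:cf} proves Theorem~\ref{thm:cf}.

\section{Examples}\label{sec:examples}

Simmons \cite{Si} proved that
\[
D(\eps)=d-\frac{d\,V}{(d+1)\zeta(d+1)}\,\eps+o(\eps)\qquad(\eps\to0),
\]
where $V$ is the volume of the unit ball of the norm. Our theorems carry this expansion, and any refinement of it, over to $\Sigma$.

\begin{example}
Let $\Sigma=\{(s,s^2):0\leq s\leq1\}$ be the parabola of Davenport's problem, and use the maximum norm. By Theorem~\ref{thm:curves} and monotonicity in $\eps$,
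\[
\dim_H\big(\Sigma\cap\Bad(\eps)\big)=1-\frac{8}{3\zeta(3)}\,\eps+o(\eps).
\]
Moreover, for all small $\eps$ outside a countable set, this dimension is exactly the same as for a given circular arc.
\end{example}

\begin{example}
For the middle-third Cantor set, Theorem~\ref{thm:digits} gives
\[
\dim_H\big(\mathcal C\cap\Bad(\eps)\big)=\frac{\log2}{\log3}-\frac6{\pi^2}\,\eps+o(\eps).
\]
\end{example}

\begin{example}
A hypothesis on $\Sigma$ is necessary. By Dirichlet's theorem, the segment $[0,1]\times\{0\}$ contains no badly approximable vector.
\end{example}

\section{Equidistribution and smoothing}\label{sec:smoothing}

The purpose of this section is to prove the smoothing inequality, Proposition~\ref{prop:smoothing}.

\subsection{Notation}

Let $\Sigma$ be as in Theorem~\ref{thm:transfer}. For a patch, let $\sigma=\varphi_*\Leb$. For a digit set, let $\sigma$ be the law of a point with independent uniform digits. In both cases, $\sigma(B(z,\ell))\asymp\ell^\alpha$ for $z\in\Sigma$ and $\ell\leq1$.

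From now on $|\cdot|$ is the Euclidean norm. Constants implied by $\lesssim$ and $O(\cdot)$ may depend on fixed sets and fixed small parameters, but not on times or test functions. For a digit set, we allow $\Z^{d+1}$ in the definition of $y_t$ to be replaced by any lattice $x$. The estimates through Proposition~\ref{prop:count} are then uniform for $x$ in compact sets.

The map $a_t$ is $e^{|t|}$-Lipschitz on $X$, and $y_t(z+v)=u(e^tv)y_t(z)$. Hence
\begin{equation}\label{eq:lip}
\dist\big(y_t(z),y_t(z')\big)\leq e^t|z-z'|.
\end{equation}
Let $\dist_n(y,y')=\max_{0\leq t\leq n}\dist(a_ty,a_ty')$, and let $Z$ be the centralizer of $\{a_t\}$. Then
\begin{equation}\label{eq:central}
\dist_n(gy,y)\leq\dist(g,1)\qquad(g\in Z,\ n\geq0).
\end{equation}
Each $g\in Z$ determines $M_g\in\mathrm{GL}_d(\R)$ by $u(v)g=gu(M_gv)$. The map $g\mapsto M_g$ is a local diffeomorphism at the identity.

The \emph{$\vartheta$-cutoff} of a set $Y$ in a metric space is the function $\max\{0,1-\dist(\cdot,Y)/\vartheta\}$. Fix an even smooth probability density $\chi$ supported in the unit ball of $\R^d$ and positive on $\{|v|\leq1/2\}$. For a function $\Phi$ on $X$, put
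\[
A_s\Phi(y)=\int\Phi\big(u(e^{-s}v)y\big)\chi(v)\,dv.
\]
We also consider functions of $(z,y)\in\R^d\times X$, on which $A_s$ acts in the second variable. For digit sets, all such functions are understood to be independent of $z$.

\subsection{Equidistribution}

We use three known results.

\begin{theorem}\label{thm:input}
The following hold for bounded Lipschitz $f:X\to\R$.
\begin{enumerate}
\item (Kleinbock--Margulis \cite{KM}.) There is $\kappa_0>0$, depending only on $d$, such that, uniformly for $y$ in compact sets,
\[
\int f(a_tu(v)y)\chi(v)\,dv=\int f\,dm+O(e^{-\kappa_0t}\|f\|).
\]
\item (Yang \cite{Ya}.) If $\varphi:[0,1]\to\R^2$ is smooth and $\det(\varphi',\varphi'')$ never vanishes, there is $\kappa>0$ such that
\[
\int_0^1f\big(a_tu(\varphi(s))\Z^3\big)\,ds=\int f\,dm+O(e^{-\kappa t}\|f\|).
\]
\item (B\'enard--He--Zhang \cite{BHZ1,BHZ2}.) For a digit set, let $\sigma^{(n)}$ be the law of $\sum_{i\leq n}b^{-i}e_i$. There is $\kappa>0$ such that, uniformly for $x$ in compact sets,
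\[
\int f\big(a_{n\log b}u(z)x\big)\,d\sigma^{(n)}(z)=\int f\,dm+O(e^{-\kappa n}\|f\|).
\]
\end{enumerate}
\end{theorem}

Part (3) is the effective equidistribution of the random walk with steps $a_{\log b}u(e/b)$, $e\in\cD$. The cited theorems are stated for smooth functions and Sobolev norms. The Lipschitz versions follow, with smaller exponents, by the usual approximation: cut off the region of injectivity radius less than $\vartheta$, whose Haar measure is at most a constant times a power of $\vartheta$, mollify at scale $\vartheta$, and take $\vartheta$ to be a small power of the error term.

The next lemma says that $\sigma$ is an average of small model measures placed at equidistributed base points.

\begin{lemma}\label{lem:base}
There are $\kappa\in(0,1]$, a probability measure $\tau$, probability measures $\sigma_t$ on $\R^d$, and linear maps $T_{t,z}$ for $z\in\supp\sigma_t$, with the following properties. The maps $T_{t,z}$ are uniformly bounded and uniformly Lipschitz in $z$. The measures $(T_{t,z})_*\tau$ have uniformly bounded support and give mass $O(\ell^\alpha)$ to balls of radius $\ell$. For bounded Lipschitz $F$ and $f$,
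\begin{gather}
\int F\,d\sigma=\iint F(z+e^{-t}T_{t,z}v)\,d\tau(v)\,d\sigma_t(z)+O\big(e^{-t}\sup|F|+e^{-2t}\Lip F\big),\label{eq:H1}\\
\int f(z,y_t(z))\,d\sigma_t(z)=\iint f(z,y)\,dm(y)\,d\sigma_t(z)+O(e^{-\kappa t}\|f\|).\label{eq:H2}
\end{gather}
For a patch, $\sigma_t=\sigma$.
\end{lemma}

\begin{proof}
For a digit set, take $n=\lceil t/\log b\rceil$, $\sigma_t=\sigma^{(n)}$, $\tau=\sigma$ and $T_{t,z}=e^tb^{-n}I_d$. Then \eqref{eq:H1} holds with no error, and \eqref{eq:H2} is Theorem~\ref{thm:input}(3).

For a patch, take $\sigma_t=\sigma$, $\tau=\Leb|_{[0,1]^\alpha}$ and $T_{t,\varphi(s)}=D\varphi(s)$. Equation \eqref{eq:H1} follows from the substitution $s\mapsto s+e^{-t}v$ and Taylor's theorem.

For $l\in\mathbb N$, consider the weights $w$ that satisfy \eqref{eq:patch} with $C=l$ and $\kappa=1/l$. These sets are closed, convex and symmetric, and they cover the Fr\'echet space $C^\infty([0,1]^\alpha)$. By Baire's theorem, one of them is a neighborhood of zero. Thus \eqref{eq:patch} holds with one exponent $\kappa'$ for all $w$, and with $C=O(\|w\|_{C^p})$ for some fixed $p$. Now freeze the first variable of $f$ on each element of a smooth partition of unity at scale $\vartheta$. The error in \eqref{eq:H2} is $O((\vartheta+\vartheta^{-\alpha-p}e^{-\kappa't})\|f\|)$, and we take $\vartheta=e^{-\kappa't/(\alpha+p+1)}$.
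\end{proof}

We fix
\[
\beta=\min\{\alpha,1\},\qquad c=\beta/8,\qquad\delta=\kappa/4 .
\]
These numbers depend only on $\Sigma$.

\subsection{Averaging over the centralizer}

By \eqref{eq:central}, a function of a long orbit segment varies slowly along $Z$. Moving along $Z$ nevertheless applies a linear map to the model measure. We can therefore use the Fourier-analytic averaging behind the theorems of Marstrand and Mattila; see \cite{Ma}.

\begin{lemma}\label{lem:average}
Let $\nu$ be a probability measure supported in a fixed ball of $\R^d$, with $\nu(B(v,\ell))\lesssim\ell^\alpha$. Let $L\geq1$, and suppose that $\Phi:X\to[0,1]$ is continuous and satisfies $|\Phi(gy)-\Phi(y)|\leq L\dist(g,1)$ for $g\in Z$. Then, for $s\geq0$,
\[
\int_X\Big|\int(\Phi-A_s\Phi)(u(v)y)\,d\nu(v)\Big|\,dm(y)\lesssim Le^{-\beta s/4}.
\]
\end{lemma}

\begin{proof}
We may assume that $s$ is large. Let $\Delta(y)$ denote the absolute value in the statement, and put $\vartheta=e^{-s/2}$. Choose $M$ uniformly in the $\vartheta$-ball about $I_d$, and let $g\in Z$ be the element near the identity with $M_g=M$. Choose $h$ uniformly in the unit ball of $\R^d$. By invariance of $m$, it suffices to bound $\mathbb E\,\Delta(gu(h)y)$ for each fixed $y$.

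We have $\Phi(gy')=\Phi(y')+O(L\vartheta)$ for all $y'$. The same holds for $A_s\Phi$, since a change of variables by $M$ alters $\chi$ by $O(\vartheta)$ in $L^1$. Let $\phi(v)=\Phi(u(v)y)$ on a sufficiently large fixed ball and $\phi=0$ elsewhere, and let $\chi_s(v)=e^{ds}\chi(e^sv)$. Then
\[
\Delta(gu(h)y)\leq\Big|\int(\phi-\phi*\chi_s)(Mv+h)\,d\nu(v)\Big|+O(L\vartheta).
\]
By Plancherel's theorem in $h$, the mean square of the integral on the right is
\begin{equation}\label{eq:plancherel}
\lesssim\int|\widehat\phi(\xi)|^2\,|1-\widehat\chi(e^{-s}\xi)|^2\;\mathbb E|\widehat\nu(M^\top\xi)|^2\,d\xi.
\end{equation}
The average of $|\widehat\nu|^2$ over any ball of radius $R$ is $O(R^{-\beta})$. This is trivial for $R\leq1$. For $R\geq1$, majorizing the indicator of the ball by a Gaussian bounds the average by a constant times $\iint e^{-R^2|v-v'|^2}d\nu(v)\,d\nu(v')\lesssim R^{-\alpha}$.

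The vector $M^\top\xi$ has density $O((\vartheta|\xi|)^{-d})$ on a ball of radius $\vartheta|\xi|$. So the expectation in \eqref{eq:plancherel} is $O((\vartheta|\xi|)^{-\beta})$. Also, $|1-\widehat\chi(e^{-s}\xi)|^2\lesssim(e^{-s}|\xi|)^\beta$ and $\|\phi\|_2\lesssim1$. Thus \eqref{eq:plancherel} is $O(e^{-\beta s/2})$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{The smoothing inequality}

Let $L\geq1$ and $0\leq s\leq n\leq\delta t$. Suppose that
\begin{itemize}
\item $w:\R^d\to[0,1]$ is $Le^t$-Lipschitz;
\item $\Phi:\R^d\times X\to[0,1]$ is $L$-Lipschitz for the metric $|z-z'|+\dist_n(y,y')$.
\end{itemize}
Thus $w$ is an arbitrary weight at resolution $e^{-t}$, and $\Phi(z,y_t(z))$ tests the orbit between times $t$ and $t+n$. Define
\[
\Err=\Big|\int w(z)\,(\Phi-A_s\Phi)(z,y_t(z))\,d\sigma(z)\Big|.
\]

\begin{lemma}\label{lem:local}
Put $t'=t+s/2$. There is a function $f:\supp\sigma_{t'}\times X\to[0,2]$ with $\|f\|\lesssim Le^n$ and $\sup_z\int f(z,\cdot)\,dm\lesssim Le^{-cs}$ such that
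\[
\Err\lesssim\int_Wf(z,y_{t'}(z))\,d\sigma_{t'}(z)+Le^{n-t},
\]
where $W$ is an $O(e^{-t'})$-neighborhood of $\supp w$.
\end{lemma}

\begin{proof}
Let $\Phi'(z,y)=\Phi(z,a_{-s/2}y)$ and $\Psi=\Phi'-A_{s/2}\Phi'$. The integrand defining $\Err$ is $F(z)=w(z)\Psi(z,y_{t'}(z))$. We have $\|\Psi\|\lesssim Le^n$, and so $\Lip F\lesssim Le^{t'+n}$ by \eqref{eq:lip}.

Apply \eqref{eq:H1} at time $t'$, with error $O(Le^{n-t})$. The inner integral vanishes unless $z\in W$. Replacing $z+e^{-t'}T_{t',z}v$ by $z$, both in $w$ and in the first variable of $\Psi$, changes it by $O(\min\{1,Le^{-s/2}\})$. Hence the asserted inequality holds with
\[
f(z,y)=\Big|\int\Psi\big(z,u(T_{t',z}v)y\big)\,d\tau(v)\Big|+\min\{1,Le^{-s/2}\}.
\]
The bound on $\|f\|$ follows from that on $\|\Psi\|$. By \eqref{eq:central}, Lemma~\ref{lem:average} applies to $\Phi'(z,\cdot)$ with $s/2$ in place of $s$, and it gives the bound on the integral of $f$.
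\end{proof}

\begin{proposition}[Smoothing inequality]\label{prop:smoothing}
We have $\Err\lesssim Le^{-cs}$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:local} and \eqref{eq:H2} give $\Err\lesssim Le^{-cs}+Le^{n-\kappa t}$. Since $\kappa t\geq4n$ and $n\geq s$, the first term dominates.
\end{proof}

\section{The upper bound}\label{sec:upper}

\subsection{Overview}

With $\kappa_0$ from Theorem~\ref{thm:input}(1), set
\begin{equation}\label{eq:constants}
Q=3/\kappa_0,\qquad\delta_1=\frac{c\delta}{20(Q+1)},\qquad\rho_0=\frac{c\delta_1}2 .
\end{equation}
Fix a compact set $K$ with $\rho=\rho(K)\leq\rho_0$, and a small number $\eta\in(0,1/10)$. Write
\[
\cS(t,t';r)=\{z\in\R^d:y_s(z)\in K^r\text{ for }t\leq s\leq t'\}.
\]

For Lebesgue measure, each unit of time spent near $K$ costs a factor of about $e^{-\rho}$. The smoothing inequality lets us charge $\sigma$ the same price on the last part of a time interval. The error is affordable because $\rho$ is small compared with $c\delta$, and we repeat the step on the remaining part.

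Playing a small codimension against a fixed gain at each scale is familiar from the work of Shmerkin--Suomala \cite{SS} on random fractals and of Yu \cite{Yu} on large missing-digit sets near manifolds. Here the gain comes from Lemma~\ref{lem:average}.

\subsection{Lebesgue measure}

The first lemma is a form of Furstenberg's principle \cite{Fu} that, in a compact family of sets closed under magnification, Hausdorff dimension controls covering numbers.

\begin{lemma}\label{lem:leb}
There is $r\in(0,1)$ such that, for all $y\in X$ and $n\geq0$,
\[
\Leb\{|v|\leq1:u(v)y\in S_n(K^r)\}\lesssim e^{-(\rho-\eta)n}.
\]
\end{lemma}

\begin{proof}
Only $y\in K^2$ can contribute. For such $y$, the compact set $\{|v|\leq1:u(v)y\in S_\infty(K)\}$ has dimension less than $d-\rho+\eta$. It is therefore covered by finitely many open balls $B(v_i,e^{-t_i})$ with $t_i\geq1$ and $\sum_ie^{-(d-\rho+\eta)t_i}\leq1$.

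By compactness, the same balls cover $\{|v|\leq1:u(v)y'\in S_{n_0}(K^r)\}$ when $y'$ is near $y$, $n_0$ is large and $r$ is small. Finitely many such covers, with common $n_0$ and $r$, serve for all $y'\in K^2$. We take $n_0$ larger than all the $t_i$ involved.

Let $p(n)$ be the supremum over $y$ of the measure in the statement. Rescaling each ball by $a_{t_i}$ gives $p(n)\leq\max\sum_ie^{-dt_i}p(n-t_i)$ for $n\geq n_0$, where the maximum is over the covers. By induction, $e^{(\rho-\eta)n}p(n)$ is bounded.
\end{proof}

We fix this $r=r(\eta)$. The next lemma is the step that we shall iterate.

\begin{lemma}\label{lem:step}
Fix $0<r'<r''\leq r$, and put $\vartheta=(r''-r')/2$ and $B=\log(1/\vartheta)$. Suppose that $B\leq s\leq\delta t/2$ and that $w:\R^d\to[0,1]$ is $O(e^t)$-Lipschitz. Then
\[
\int_{\cS(t,t+2s;r')}w\,d\sigma\lesssim e^{-(\rho-\eta)s}\int_{\cS(t,t+s;r'')}w\,d\sigma+\Err.
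\]
Here $\Err$ is formed at time $t$ with $n=2s$, with the operator $A_{s+B}$, and with the $\vartheta$-cutoff $\Phi$ of $S_{2s}(K^{r'})$ for $\dist_{2s}$. In particular, $\Err\lesssim e^{-cs}$.
\end{lemma}

\begin{proof}
The left side is at most $\int w(z)A_{s+B}\Phi(y_t(z))\,d\sigma(z)+\Err$. Suppose that $|v|\leq1$ and $\Phi(u(e^{-s-B}v)y)>0$. Then $u(e^{-s-B}v)y\in S_{2s}(K^{r'+\vartheta})$. It follows that $y\in S_s(K^{r''})$ and that $u(v)a_{s+B}y\in S_{s-B}(K^r)$. By Lemma~\ref{lem:leb},
\[
A_{s+B}\Phi\lesssim e^{-(\rho-\eta)s}\,\mathbf 1_{S_s(K^{r''})}.
\]
The last assertion is Proposition~\ref{prop:smoothing}.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proposition}\label{prop:count}
For all $N\geq0$, we have $\sigma\big(\cS(2\eta N,N;r/2)\big)\lesssim e^{-(\rho-5\eta)N}$.
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Let $N_l=(1-\delta/4)^lN$, and let $l_0$ be the first index with $N_{l_0}\leq4\eta N$. It does not depend on $N$. Fix radii $r/2=r_0<\cdots<r_{l_0}=r$, and put
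\[
p_l=e^{\rho N_l}\,\sigma\big(\cS(2\eta N,N_l;r_l)\big).
\]
For $l<l_0$, take $s=\delta N_l/4$ and $t=N_l-2s\geq2\eta N$. Let $w$ be the $(r_{l+1}-r_l)e^{-t}$-cutoff of $\cS(2\eta N,t;r_l)$. By \eqref{eq:lip}, it is supported in $\cS(2\eta N,t;r_{l+1})$. Since $\rho\leq c\delta/4$, Lemma~\ref{lem:step} gives
\[
p_l\lesssim e^{\eta(N_l-N_{l+1})}p_{l+1}+1.
\]
As $p_{l_0}\leq e^{4\eta N}$, we conclude that $p_0\lesssim e^{5\eta N}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:transfer}]
The set $\Sigma\cap E(K)$ is contained in the union over $t\in\mathbb N$ of the sets $\Sigma\cap\bigcap_N\cS(t,N;r/4)$. Fix one of them. For large $N$, its $(r/4)e^{-N}$-neighborhood lies in $\cS(2\eta N,N;r/2)$. By Proposition~\ref{prop:count} and the lower bound $\sigma(B(z,\ell))\gtrsim\ell^\alpha$, its upper box dimension is at most $\alpha-\rho+5\eta$. Thus $\dim_H(\Sigma\cap E(K))\leq\alpha-\rho+5\eta$, and $\eta$ is arbitrary.
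\end{proof}

\section{Small families of balls}\label{sec:thin}

\subsection{Overview}

A lower bound on the mass of surviving orbits does not by itself bound Hausdorff dimension from below. A few balls of radius $e^{-j}$ might contain most of the orbits that survive to a later time. The following proposition excludes this.

\begin{proposition}\label{prop:thin}
Fix $\gamma\in(0,1)$, and suppose that $\eta\leq c\gamma/200$. Let $R$ be a union of at most $e^{(\alpha-\rho-\gamma)j}$ balls of radius $2e^{-j}$. Then, for $j\leq N\leq(1+\delta)j$,
\[
\sigma\big(R\cap\cS(\eta j,N;r/8)\big)\lesssim e^{-\rho N-c\gamma j/32}.
\]
\end{proposition}

For digit sets we can restart the upper bound inside each ball. For patches we cannot, because equidistribution is known from only one initial lattice. We must then apply Lemma~\ref{lem:step} on intervals as short as $\gamma j$, where the error $e^{-cs}$ may exceed the total surviving mass $e^{-\rho j}$. We therefore first bound the error relative to that mass.

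\subsection{A relative error bound}

\begin{lemma}\label{lem:relative}
Let $\Sigma$ be a patch. In Lemma~\ref{lem:step}, suppose that $t=j$, that $s\geq\gamma j/4$, and that $w$ is supported in $\cS(\eta j,j;r/4)$. Then
\[
\Err\lesssim e^{-(\rho-5\eta)j-cs/2}.
\]
\end{lemma}

\begin{proof}
If $s\geq\delta_1j$, then $cs/2\geq\rho j$, and the bound $\Err\lesssim e^{-cs}$ suffices. Suppose that $s<\delta_1j$ and that $j$ is large. Put $j'=j+(s+B)/2$. The set $W$ in Lemma~\ref{lem:local} lies in $\cS(\eta j,j;r/3)$, so
\begin{equation}\label{eq:rel1}
\Err\lesssim\int_{\cS(\eta j,j;r/3)}f(z,y_{j'}(z))\,d\sigma(z)+e^{2s-j}.
\end{equation}
Here $\|f\|\lesssim e^{2s}$, and $\int f(z,\cdot)\,dm\lesssim e^{-cs}$ for $z\in\Sigma$. Extend $f$ to $\R^d\times X$ with the same Lipschitz constant and values in $[0,2]$.

We estimate the integral by smoothing a second time, from an earlier start. Let
\[
h=(1-\delta/2)j,\qquad i=j-Qs,\qquad\vartheta'=r/12,\qquad s'=i-h+\log(1/\vartheta').
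\]
By \eqref{eq:constants}, we have $\delta j/4\leq s'\leq j'-h\leq\delta h$. Let $w'$ be the $\vartheta'e^{-h}$-cutoff of $\cS(\eta j,h;r/3)$. Let $\Phi_0$ be the $\vartheta'$-cutoff of $S_{i-h}(K^{r/3})$ for $\dist_{i-h}$, and put
\[
\Phi_1(z,y)=\tfrac12\Phi_0(y)f(z,a_{j'-h}y).
\]
Proposition~\ref{prop:smoothing} applies at time $h$, with $n=j'-h$ and $L=O(e^{2s})$. It shows that the integral in \eqref{eq:rel1} is
\[
\lesssim\int w'(z)A_{s'}\Phi_1(z,y_h(z))\,d\sigma(z)+e^{2s-c\delta j/4}.
\]

The value $A_{s'}\Phi_1(z,y)$ vanishes unless $y\in S_{i-h}(K^{r/2})$. In that case $a_{s'}y$ lies in a fixed compact set. Since $j'-h-s'\geq Qs$ for large $j$, Theorem~\ref{thm:input}(1) gives, for $z\in\Sigma$,
\[
A_{s'}\Phi_1(z,y)\leq\int f\big(z,a_{j'-h-s'}u(v)a_{s'}y\big)\chi(v)\,dv\lesssim e^{-cs}+e^{2s-\kappa_0Qs}\lesssim e^{-cs}.
\]
Consequently,
\[
\Err\lesssim e^{-cs}\,\sigma\big(\cS(\eta j,i;r/2)\big)+e^{2s-c\delta j/4}.
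\]
We have $\eta j\leq2\eta i$ and $\rho Q\leq c/2$. So Proposition~\ref{prop:count} bounds the first term by a constant times $e^{-(\rho-5\eta)j-cs/2}$. The second term is at most $e^{-\rho j-cs/2}$, because $3\delta_1+\rho\leq c\delta/4$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:thin}}

\begin{proof}
Suppose first that $\Sigma$ is a digit set. Let $n=\lceil j/\log b\rceil$ and $j'=n\log b$. The cylinders of length $n$ that meet $R$ have total mass $O(e^{-(\rho+\gamma)j})$. If a cylinder with base point $z_0$ meets $\cS(\eta j,N;r/8)$, then $y_{j'}(z_0)$ lies in a fixed compact set. Apply Proposition~\ref{prop:count} with this initial lattice. It shows that $\cS(\eta j,N;r/8)$ has conditional mass $O(e^{-(\rho-5\eta)(N-j)})$ in the cylinder; this is trivial if $N<j'$. The total is $O(e^{-\rho N-\gamma j+5\eta j})$, as required.

Now let $\Sigma$ be a patch, and let $j$ be large. Let $w$ be the $(r/8)e^{-j}$-cutoff of $R\cap\cS(\eta j,j;r/8)$. It is supported in $\cS(\eta j,j;r/4)$, and $\int w\,d\sigma\lesssim e^{-(\rho+\gamma)j}$. Put $n_l=2^{-l}(N-j)$, and let $l_0$ be the first index with $n_{l_0}\leq\gamma j/2$. This index is bounded in terms of $\gamma$. Fix an increasing sequence $r/8=r_0<r_1<\cdots<r$, and let
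\[
q_l=e^{\rho(j+n_l)}\int_{\cS(j,j+n_l;r_l)}w\,d\sigma.
\]
For $l<l_0$, apply Lemmas~\ref{lem:step} and~\ref{lem:relative} with $s=n_{l+1}>\gamma j/4$. Since $2\rho\leq c/4$,
\[
q_l\lesssim e^{\eta s}q_{l+1}+e^{5\eta j+2\rho s-cs/2}\leq e^{\eta s}q_{l+1}+e^{5\eta j-c\gamma j/16}.
\]
Also, $q_{l_0}\lesssim e^{-\gamma j/2}$. Hence $q_0\lesssim e^{6\eta j-c\gamma j/16}\leq e^{-c\gamma j/32}$.
\end{proof}

\section{The lower bound}\label{sec:lower}

\subsection{Overview}

We take a set $F\subset\R^d$ of nearly maximal dimension whose orbits stay in $K$, and look for orbits from $\Sigma$ that follow pieces of these orbits. At each stage, smoothing shows that the expected share of them can be continued. Passing from one piece to the next creates a displacement along $Z$, which the flow does not contract. We make these displacements summable. Finally, Proposition~\ref{prop:thin} allows us to avoid any cover that is too small.

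\subsection{A regular set of surviving orbits}

\begin{lemma}\label{lem:regular}
There are $y_*\in X$ and a nonempty compact set $F\subset\R^d$ with $u(F)y_*\subset S_\infty(K)$ such that, for all $v\in F$ and $0\leq j\leq n$,
\[
\frac{\Leb\{v'\in B(v,e^{-j}):\dist(v',F)\leq e^{-n}\}}{\Leb B(v,e^{-j})}\gtrsim e^{-\rho(n-j)-3\eta n}.
\]
\end{lemma}

\begin{proof}
By the definition of $\rho$ and Frostman's lemma, there are $y_*$ and a compactly supported probability measure $\nu$ on $\{v:u(v)y_*\in S_\infty(K)\}$ with $\nu(B(v,\ell))\lesssim\ell^{d-\rho-\eta}$. Applying Lemma~\ref{lem:leb} to the $r\ell$-neighborhood of $\supp\nu$, we see that $O(\ell^{-(d-\rho+\eta)})$ dyadic cubes of side $\ell$ meet $\supp\nu$.

List the dyadic cubes of side at most $\ell_0$ so that each appears infinitely often. Go through the list, deleting a cube of side $\ell$ whenever its remaining mass is less than $\ell^{d-\rho+2\eta}$. The total loss is $O(\ell_0^\eta)$, which is less than $1/2$ for small $\ell_0$. In the limiting measure $\nu'$, each listed cube has mass zero or at least $\ell^{d-\rho+2\eta}$.

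Let $F=\supp\nu'$. For $v\in F$, we have $\nu'(B(v,e^{-j}))\gtrsim e^{-(d-\rho+2\eta)j}$. By the Frostman bound, $F\cap B(v,e^{-j})$ contains $\gtrsim e^{(d-\rho)(n-j)-3\eta n}$ points at mutual distances at least $e^{-n}$. Each contributes volume $\gtrsim e^{-dn}$ to the numerator.
\end{proof}

\subsection{Proof of the lower bound}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:transfer}]
Suppose that
\[
\dim_H\big(\Sigma\cap E(K^{r_*})\big)<\alpha-\rho-\gamma
\]
for some $r_*>0$ and $\gamma\in(0,1)$. Put $\Lambda=24/\delta$, and choose $\eta>0$ with
\begin{equation}\label{eq:eta}
\eta\leq\frac{c\gamma}{200},\qquad\Lambda\eta<\min\Big\{\frac{c\gamma}{64},\frac{c\delta}{10}\Big\}.
\end{equation}
Let $r$, $y_*$ and $F$ be given by Lemmas~\ref{lem:leb} and~\ref{lem:regular}.

\smallskip
\emph{Step 1: the sets $C_k$.} Let $t_1$ be large, and put
\[
t_k=(1+\delta/3)^{k-1}t_1\quad(k\geq0),\qquad\theta_k=1/t_k,\qquad r_1=\theta_1,\qquad r_{k+1}=r_k+C_*\theta_k.
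\]
The constant $C_*\geq2$ depends only on $d$ and is fixed in Step 2. Since $\sum_k\theta_k=O(1/t_1)$, we may assume that $r_k\leq\min\{r/8,r_*\}$ for all $k$. The implied constants below do not depend on $k$ or $t_1$.

By assumption, $\Sigma\cap E(K^{r_*})$ is covered by sets $R_j$, indexed by integers $j\geq t_1/\eta$, where $R_j$ is a union of at most $e^{(\alpha-\rho-\gamma)j}$ open balls of radius $e^{-j}$. Put $R_j=\varnothing$ for smaller $j$. Define
\[
G_k=\{g\,a_{t_k-t_1}u(v)y_*:\ g\in Z,\ \dist(g,1)\leq r_k,\ v\in F\}.
\]
For $k\geq1$, let $C_k$ be the set of $z\in\R^d$ such that
\begin{enumerate}
\item[(i)] $z\in\cS(t_1,t_k;r_k)$;
\item[(ii)] $\dist(y_{t_k}(z),G_k)\leq\theta_k$;
\item[(iii)] $\dist(z,R_j)\geq(1-r_k)e^{-j}$ for all $j\leq t_{k-1}$.
\end{enumerate}
We claim that
\begin{equation}\label{eq:induction}
\sigma(C_k)\geq e^{-(\rho+\Lambda\eta)t_k}\qquad(k\geq1).
\end{equation}
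Granting this, choose $z_k\in C_k\cap\Sigma$, and let $z$ be a limit point. By (i), $z\in\Sigma\cap E(K^{r_*})$. By (iii), $z$ lies in no $R_j$. This is the desired contradiction.

For $k=1$, fix $y\in u(F)y_*$. Then $C_1$ contains every $z$ with $\dist(y_{t_1}(z),y)\leq\theta_1$. Applying \eqref{eq:H1} and \eqref{eq:H2} to the $\theta_1$-cutoff of $\{y\}$ gives $\sigma(C_1)\gtrsim t_1^{-\dim X}$. So \eqref{eq:induction} holds for $k=1$ when $t_1$ is large.

\smallskip
\emph{Step 2: continuation for Lebesgue measure.} Fix $k\geq1$, and write $h=t_{k+1}-t_k$ and $n=t_{k+1}-t_{k-1}$. Let $Y$ be the set of $y\in X$ such that
\[
a_{t-t_{k-1}}y\in K^{r_{k+1}-\theta_k}\quad\text{for }\max\{t_1,t_{k-1}\}\leq t\leq t_{k+1},
\qquad\dist(a_ny,G_{k+1})\leq\theta_{k+1}/2 .
\]
Take $z\in C_k$. By (ii), we can write $y_{t_k}(z)=gp\,y_0$, where
\[
g\in Z,\qquad\dist(g,1)\leq r_k,\qquad\dist(p,1)=O(\theta_k),\qquad y_0=a_{t_k-t_1}u(v_0)y_*,\quad v_0\in F.
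\]
For small $v\in\R^d$, block Gaussian elimination gives
\begin{equation}\label{eq:gauss}
u(v)gp=gg'\,u^-u(v'),
\end{equation}
where $g'\in Z$ and $u^-$ is block lower triangular with identity diagonal blocks. The map $v\mapsto v'$ has derivative close to $I_d$ and sends $0$ to a point of size $O(\theta_k)$. So there is $C_0$, depending only on $d$, such that the image of $B(0,C_0\theta_k/2)$ contains $B(0,\theta_k)$. For $|v|\leq C_0\theta_k$, both $g'$ and $u^-$ are within $O(\theta_k)$ of the identity.

Call $v\in B(0,C_0\theta_k/2)$ \emph{good} if there is $v_1\in F$ such that $v''=v'-e^{t_k-t_1}(v_1-v_0)$ satisfies $|v''|\leq\theta_{k+1}e^{-h}/10$. By Lemma~\ref{lem:regular}, the proportion of good $v$ is $\gtrsim e^{-\rho h-4\eta t_{k+1}}$.

Let $v$ be good, and put $z'=z+e^{-t_k}v$. For $t_1\leq t\leq t_k$, the point $y_t(z')$ is within $r_k+C_0\theta_k$ of $K$, by (i) and \eqref{eq:lip}. For $0\leq t\leq h$, equation \eqref{eq:gauss} gives
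\[
y_{t_k+t}(z')=gg'\,(a_tu^-a_{-t})\,u(e^tv'')\;a_{t_k-t_1+t}u(v_1)y_*.
\]
The last lattice lies in $K$, and $a_tu^-a_{-t}$ is within $O(\theta_ke^{-t})$ of the identity. Thus $y_{t_k+t}(z')$ is within $r_k+O(\theta_k)$ of $K$. At $t=h$, it is within $\theta_{k+1}/2$ of $gg'a_{t_{k+1}-t_1}u(v_1)y_*$. The constants here depend only on $d$. Choosing $C_*$ large, we obtain $y_{t_{k-1}}(z')\in Y$.

Let $\Phi$ be the $(\theta_{k+1}/2)$-cutoff of $Y$ for $\dist_n$, and let $s=t_k-t_{k-1}-\log(C_0\theta_k)$. We have shown that, for large $t_1$,
\begin{equation}\label{eq:continue}
A_s\Phi\big(y_{t_{k-1}}(z)\big)\geq e^{-\rho h-5\eta t_{k+1}}\qquad(z\in C_k).
\end{equation}

\smallskip
\emph{Step 3: continuation for $\sigma$.} Let $w$ be the $\theta_ke^{-t_{k-1}}$-cutoff of $C_k$. We have $\delta t_{k-1}/3\leq s\leq n\leq\delta t_{k-1}$. So Proposition~\ref{prop:smoothing} applies at time $t_{k-1}$ with $L=O(t_k)$. Together with \eqref{eq:continue}, it yields
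\[
\int w(z)\Phi\big(y_{t_{k-1}}(z)\big)\,d\sigma(z)\geq e^{-\rho h-5\eta t_{k+1}}\sigma(C_k)-O\big(e^{-c\delta t_{k+1}/5}\big).
\]
Every point where the integrand is positive satisfies conditions (i) and (ii) for $k+1$. It also satisfies condition (iii) for $k+1$ at all levels $j\leq t_{k-1}$.

It remains to discard the points within $e^{-j}$ of $R_j$ for $t_{k-1}<j\leq t_k$. If $R_j\neq\varnothing$, then $\eta j\geq t_1$, so all points under consideration lie in $\cS(\eta j,t_{k+1};r/8)$. Moreover, $t_{k+1}\leq(1+\delta)j$. By Proposition~\ref{prop:thin}, the discarded mass is $O(e^{-(\rho+c\gamma/64)t_{k+1}})$. Therefore
\[
\sigma(C_{k+1})\geq e^{-\rho h-5\eta t_{k+1}}\sigma(C_k)-O\big(e^{-c\delta t_{k+1}/5}+e^{-(\rho+c\gamma/64)t_{k+1}}\big).
\]
Assume \eqref{eq:induction} for $k$. Since $\Lambda h\geq6t_{k+1}$, the first term is at least $2e^{-(\rho+\Lambda\eta)t_{k+1}}$ for large $t_1$. By \eqref{eq:eta} and $\rho\leq c\delta/10$, the error is then at most $e^{-(\rho+\Lambda\eta)t_{k+1}}$. This proves \eqref{eq:induction} for $k+1$.
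\end{proof}

\subsection{Completion of the proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:curves} and~\ref{thm:digits}]
An arc as in Theorem~\ref{thm:curves} is an equidistributing patch. Indeed, \eqref{eq:patch} for a positive weight $w$ is Theorem~\ref{thm:input}(2) for a reparametrization of the arc, and every smooth weight is a difference of positive ones. So Theorem~\ref{thm:transfer} applies to $\Sigma$ in both theorems. It also applies to the digit set $[0,1]^d$.

Write $\rho(\eps)=\rho(K_\eps)$, and let $\eps<\eps'$. Then $K_{\eps'}^{\,r}\subset K_\eps$ for small $r$. The orbit of each point of $\Bad(\eps')$ therefore enters $S_\infty(K_\eps)$, which gives $\rho(\eps)\leq d-D(\eps')$. By the Jarn\'ik--Schmidt theorem, $\rho(\eps)\to0$ as $\eps\to0$. For small $\eps<\eps'$, Theorem~\ref{thm:transfer} now gives
\[
\alpha-\rho(\eps')\leq\dim_H\big(\Sigma\cap\Bad(\eps)\big)\leq\alpha-\rho(\eps),
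\qquad d-\rho(\eps')\leq D(\eps)\leq d-\rho(\eps).
\]
The second chain uses the $\Z^d$-periodicity of $\Bad(\eps)$. Combining the two, we obtain, for small $\eps''<\eps<\eps'$,
\[
\alpha+D(\eps')-d\;\leq\;\dim_H\big(\Sigma\cap\Bad(\eps)\big)\;\leq\;\alpha+D(\eps'')-d .
\]
This proves \eqref{eq:main} at every small continuity point of $D$. When $d=1$, the function $D$ is continuous everywhere by a theorem of Moreira \cite{Mo}.
\end{proof}

\appendix

\section{Bounded partial quotients}\label{app:cf}

Here we prove Theorem~\ref{thm:cf}. Let $z$ be irrational, with partial quotients $\mathsf a_n$ and convergents $p_n/q_n$. We use a classical fact \cite[Theorem 172]{HW}. The bases $(x',q')$, $(x'',q'')$ of $u(z)\Z^2$ with $0<q'<q''$ and $-x'/x''>1$ come from consecutive convergents. For the basis with $q''=q_n$,
\[
-x'/x''=[\mathsf a_{n+1};\mathsf a_{n+2},\ldots],\qquad q'/q''=[0;\mathsf a_n,\ldots,\mathsf a_1].
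\]
Both ratios are preserved by $a_t$.

Let $\Omega$ be the closure of the set of all accumulation points of the orbits $y_t(z)$, $z\in\cA_N$, as $t\to\infty$. It is compact, since $\cA_N\subset\Bad(1/(N+2))$ for the usual absolute value. Clearly $\cA_N\subset E(\Omega)$.

\begin{lemma}\label{lem:cf}
For sufficiently small $r>0$, we have $E(\Omega^r)=\cA_N$.
\end{lemma}

\begin{proof}
Since $\Omega^1$ is compact, $E(\Omega^1)\subset\cA_{N'}$ for some $N'$ depending only on $N$. Let $r\leq1$, and suppose that $z\in E(\Omega^r)$ has $\mathsf a_{n+1}>N$ for infinitely many $n$. Take a large such $n$, and put $t=2\log q_n$. The corresponding basis of $y_t(z)$ has $q''=1$, and $|x'|$ and $|x''|$ lie in $[1/(N'+2),1]$. It satisfies
\begin{equation}\label{eq:basis}
0<q'<q'',\qquad-x'/x''>N+1,
\end{equation}
with margins depending only on $N'$.

If $r$ is small in terms of $N$, every lattice within $3r$ of $y_t(z)$ therefore has a basis satisfying \eqref{eq:basis} with $q''\geq1/2$. For large $n$, we have $y_t(z)\in\Omega^{2r}$. So these lattices include $y_{t'}(z')$ for some $z'\in\cA_N$ and arbitrarily large $t'$. Then $z'$ has infinitely many partial quotients larger than $N$, a contradiction.
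\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cf}]
Take $r$ from Lemma~\ref{lem:cf}, and put $K=\Omega^{r/2}$. Then $E(K)=E(K^{r/2})=\cA_N$. The orbit of each point of $\cA_N$ enters $S_\infty(K)$, so $\rho(K)\leq1-\dim_H\cA_N$. By Jarn\'ik's theorem, this tends to $0$ as $N\to\infty$. For large $N$, apply Theorem~\ref{thm:transfer} to $\Sigma$ and to $[0,1]$. It gives $\dim_H(\Sigma\cap\cA_N)=\alpha-\rho(K)$ and $\dim_H\cA_N=1-\rho(K)$, which proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABV} J.~An, V.~Beresnevich and S.~Velani, \emph{Badly approximable points on planar curves and winning}, Adv. Math. 324 (2018).

\bibitem{BV} D.~Badziahin and S.~Velani, \emph{Badly approximable points on planar curves and a problem of Davenport}, Math. Ann. 359 (2014).

\bibitem{BHZ1} T.~B\'enard, W.~He and H.~Zhang, \emph{Khintchine dichotomy for self-similar measures}, arXiv preprint (2024).

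\bibitem{BHZ2} T.~B\'enard, W.~He and H.~Zhang, \emph{Khintchine dichotomy and Schmidt estimates for self-similar measures on $\R^d$}, arXiv preprint (2025).

\bibitem{Be} V.~Beresnevich, \emph{Badly approximable points on manifolds}, Invent. Math. 202 (2015).

\bibitem{BFS} R.~Broderick, L.~Fishman and D.~Simmons, \emph{Quantitative results using variants of Schmidt's game: dimension bounds, arithmetic progressions, and more}, Acta Arith. 188 (2019).

\bibitem{BK} R.~Broderick and D.~Kleinbock, \emph{Dimension estimates for sets of uniformly badly approximable systems of linear forms}, Int. J. Number Theory 11 (2015).

\bibitem{Da} S.~G.~Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. 359 (1985).

\bibitem{Fu} H.~Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).

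\bibitem{HW} G.~H.~Hardy and E.~M.~Wright, \emph{An Introduction to the Theory of Numbers}, Oxford University Press.

\bibitem{He} D.~Hensley, \emph{Continued fraction Cantor sets, Hausdorff dimension, and functional analysis}, J. Number Theory 40 (1992).

\bibitem{Ja} V.~Jarn\'ik, \emph{Zur metrischen Theorie der diophantischen Approximationen}, Prace Mat.-Fiz. 36 (1928--29).

\bibitem{KM} D.~Kleinbock and G.~Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996).

\bibitem{KW} D.~Kleinbock and B.~Weiss, \emph{Badly approximable vectors on fractals}, Israel J. Math. 149 (2005).

\bibitem{KTV} S.~Kristensen, R.~Thorn and S.~Velani, \emph{Diophantine approximation and badly approximable sets}, Adv. Math. 203 (2006).

\bibitem{Ma} P.~Mattila, \emph{Fourier Analysis and Hausdorff Dimension}, Cambridge University Press, 2015.

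\bibitem{Mo} C.~G.~Moreira, \emph{Geometric properties of the Markov and Lagrange spectra}, Ann. of Math. 188 (2018).

\bibitem{Sc} W.~M.~Schmidt, \emph{Badly approximable systems of linear forms}, J. Number Theory 1 (1969).

\bibitem{Sh} P.~Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).

\bibitem{SS} P.~Shmerkin and V.~Suomala, \emph{Spatially independent martingales, intersections, and applications}, Mem. Amer. Math. Soc. 251 (2018).

\bibitem{Si} D.~Simmons, \emph{A Hausdorff measure version of the Jarn\'ik--Schmidt theorem}, Math. Proc. Cambridge Philos. Soc. 164 (2018).

\bibitem{Wu} M.~Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019).

\bibitem{Ya} L.~Yang, \emph{Effective version of Ratner's equidistribution theorem for $\mathrm{SL}(3,\R)$}, Ann. of Math. 202 (2025).

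\bibitem{Yu} H.~Yu, \emph{Missing digits points near manifolds}, arXiv preprint (2023).

\end{thebibliography}

\end{document}
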